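\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\ex}[1]{\langle #1 \rangle}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{The Values of Nonlocal Games via C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real numbers are quantum values of nonlocal games: they are exactly the limits in $[0,1]$ of computable increasing sequences of rationals. In particular, there is a single finite game whose quantum value is not computable. We start by attaching a Bell functional to every finitely presented C$^*$-algebra. We then show that the relations printed by a computer program can be enforced by one such algebra, at a cost polynomial in the running time and without losing traces. We use these algebras to build games whose value is the top eigenvalue of an infinite Jacobi matrix. Finally, we give a game whose commuting operator value is not computable.
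\end{abstract}

\maketitle

\section{Introduction}

Let $\cl G$ be a two-player nonlocal game with finitely many questions and answers and with rational question probabilities. Let $\omega_q(\cl G)$ and $\omega_{qc}(\cl G)$ denote its quantum and commuting operator values. Call a real number {\bf left-computable} if it is the limit of a computable increasing sequence of rationals. A search through finite dimensional strategies shows that $\omega_q(\cl G)$ is left-computable, and the hierarchy of \cite{NPA} shows the same for $1-\omega_{qc}(\cl G)$.

Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen \cite{JNVWY} proved that no algorithm approximates $\omega_q(\cl G)$ from a description of $\cl G$, and J. Lin \cite{Lin} proved the analogue for $\omega_{qc}$. Exact questions about values and correlations are also undecidable (\cite{Sl}, \cite{MNY}, \cite{FMS}, \cite{NPAnot}, \cite{DM}). These theorems concern infinite families of instances, and they do not say what kind of number the value of one game can be. To our knowledge it has been open whether an individual value can fail to be computable, or even fail to be algebraic.

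We settle this for $\omega_q$ by showing that {\em every left-computable number in $[0,1]$ is the quantum value of a game} (Theorem~\ref{main}). There is a similar classification of the entropies of multidimensional shifts of finite type, due to M. Hochman and T. Meyerovitch \cite{HM}.

Our starting point is the method of C. Ortiz and V. Paulsen \cite{OP}, which builds on \cite{PSSTW}. They replace a game by the universal C$^*$-algebra of its rules, so that winning strategies become traces and questions of complexity become questions about representations. We wish to use one finitely presented algebra to hold the algebras of infinitely many games. The players choose an infinite binary sequence, and for each prefix they must supply a trace on the algebra of a corresponding game. These games come from the form of MIP$^*=$ RE due to A. Natarajan and T. Zhang \cite{NZ}. The embedding theorem that we need is in the tradition of the quantitative Higman theorems of \cite{BORS} and \cite{MSZ} and of the machines of \cite{Gr}. We prove it from scratch, since it must preserve Connes embeddability.

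The players must also be paid according to their sequence. Here traces are not enough, because a small departure from a tracial state can gain to first order while being penalized only to second order. So we let the players walk on a chain and compute their best state exactly. Such chains appear in work of K. P\'al and T. V\'ertesi \cite{PV} and of A. Coladangelo \cite{Co}.

Finally, we combine the same construction with Lin's theorem to obtain a game whose commuting operator value is not computable. The appendix states the results that we quote.

\section{The Game of a Presentation}

Throughout, $t\in\{q,qc\}$. A {\bf symmetry} is a self-adjoint unitary $g$, and we put $g^{\pm}=(1\pm g)/2$. Given a strategy with state $\psi$, we write $\ex{P}=\langle P\psi,\psi\rangle$.

A {\bf Bell functional} is a rational linear combination of $1$ and of terms $\ex{AB}$. Here $A$ is the symmetry given by a $\pm1$-valued function of Alice's answer to one question, $B$ is the same for Bob, and no two terms use the same pair of questions. Questions with only one answer are allowed, so $\ex{A}$ is a possible term. The {\bf weight} is the sum of the absolute values of the coefficients, and the {\bf $t$-value} is the supremum over $t$-strategies.

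\begin{lemma}\label{togame}
Let $\cl B$ be a Bell functional of weight $L$, and let $r_0$ and $c>0$ be rationals with $cL\le\min(r_0,1-r_0)$. Then there is a game whose winning probability is $r_0+c\cl B$.
\end{lemma}
\begin{proof}
For a term $\gamma\ex{AB}$, the referee asks its pair of questions with probability $2c|\gamma|$ and accepts when the product of the two signs is the sign of $\gamma$. This contributes $c|\gamma|+c\gamma\ex{AB}$. The constant term is treated in the same way on a new pair of one-answer questions. On two more such pairs, asked with probabilities $r_0-cL$ and $1-r_0-cL$, the referee always accepts and always rejects, respectively.
\end{proof}

\begin{defn}
A {\bf presentation} $\Gamma$ is a finite set of generators together with finitely many noncommutative polynomials in them, with integer coefficients, called relations. Its {\bf size} is its length with the coefficients written in unary. We let $\cl A(\Gamma)$ be the universal C$^*$-algebra generated by symmetries at which the relations vanish. A {\bf $t$-algebra} is a II$_1$ factor, required to be Connes embeddable when $t=q$. A {\bf $t$-representation} of $\Gamma$ is a unital $*$-homomorphism from $\cl A(\Gamma)$ to a $t$-algebra.
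\end{defn}

We write relations as equations and clear denominators without comment. A projection generator stands for $g^+$, where $g$ is a generator. A unitary generator stands for a product of six generators. By \cite{BNS}, it can be given any unitary value in a $t$-algebra.

\begin{defn}
A {\bf $\delta$-model} of $\Gamma$ consists of a unit vector $\psi$ and symmetries $A_g,B_g$ for each generator $g$, such that every $A_g$ commutes with every $B_h$, and
\[\|(A_g-B_g)\psi\|\le\delta,\qquad \|\varphi(A)\psi\|\le\delta\]
for all generators $g$ and relations $\varphi$.
\end{defn}

In a model, polynomials are evaluated at the $A_g$ unless we say otherwise. A {\bf contraction of length $\ell$} is a convex combination $w$ of words of length at most $\ell$ and their negatives. We let $w^B$ be the result of reversing these words and evaluating them at the $B_g$.

\begin{lemma}\label{move}
In a $\delta$-model, let $w$ be a contraction of length $\ell$ and let $P$ commute with every $B_g$. Then $\|(w-w^B)\psi\|\le\ell\delta$ and $\|Pw\psi\|\le\|P\psi\|+\ell\delta\|P\|$.
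\end{lemma}
\begin{proof}
The vector $w'g\psi$ is within $\delta$ of $B_gw'\psi$, so the first claim follows by induction and convexity. For the second, $Pw^B\psi=w^BP\psi$.
\end{proof}

We write $P\approx Q$ when $\|(P-Q)\psi\|$ is at most $\delta$ times a polynomial in the parameter under discussion. Multiplying by a contraction on the left does not increase this error. By the lemma, multiplying on the right increases it only {\em additively}. Thus relations may be applied inside words, and a derivation of polynomial length gives a polynomial error.

The next proof uses the idea of testing a linear relation among projections, as in \cite{DPP}, and a conjugacy gadget in the style of \cite{Sl}.

\begin{prop}\label{penalty}
Let $\Gamma$ be a presentation of size $s$. There is a Bell functional $\cl P$ of weight $\poly(s)$, in which each generator is a two-answer question for both players, such that:
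\begin{enumerate}
\item in every strategy $\cl P\ge0$, and these questions give a $\sqrt{\cl P}$-model of $\Gamma$;
\item every representation of $\Gamma$ in a $t$-algebra $M$ extends to measurements in $M\otimes M_4$ which have $\cl P=0$ when Alice and Bob use them on the left and right of $L^2(M\otimes M_4)$, in the trace vector.
\end{enumerate}
\end{prop}
\begin{proof}
We introduce further variables. Every variable $v$ is a two-answer question, and we put $\|(A_v-B_v)\psi\|^2=2-2\ex{A_vB_v}$ into $\cl P$. Two kinds of conditions can be imposed directly.

To require that at most three variables commute and satisfy a Boolean constraint, give Alice a question whose answers are the satisfying assignments. It provides commuting symmetries $A'_v$, and we add the terms $\|(A'_v-B_v)\psi\|^2$. Moving letters through Bob as in Lemma~\ref{move}, we can replace a product of the $A_v$ by the same product of the $A'_v$. So the commutation relations and the constraint hold up to $O(\sqrt{\cl P})$.

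To require $l:=\sum\alpha_vv=0$, add
\[2\ex{l(A)l(B)}+\Big(\sum\alpha_v^2\Big)\sum_v\|(A_v-B_v)\psi\|^2 .\]
By Cauchy--Schwarz, this is at least
\[2\ex{l(A)l(B)}+\|(l(A)-l(B))\psi\|^2=\|l(A)\psi\|^2+\|l(B)\psi\|^2.\]

Squaring the linear relation $5Y=3X+4Z$ shows that $X$ and $Z$ anticommute. Take two such pairs $X,Z$ and $X',Z'$. To require $aba=c$, make $X',Z'$ commute with $a,b,c$ and add variables $a'=aX'$ and $h$. Impose the Boolean constraints ``$h=b$ if $Z'=1$'' and ``$h=c$ if $Z'=-1$'', and make $a'$ commute with $h$. Then
\[Z'^+b+Z'^-c=h=a'ha'=Z'^-aba+Z'^+aca.\]
Hence $Z'^-(aba-c)=0$, and conjugating by $X'$ gives $aba=c$.

Now make $X,Z$ commute with the generators. Add variables $C_g=Z^++Z^-g$. For the suffixes $w$ of the words in the relations, add variables $[w]$ with $[1]=X$ and $[gw]=C_g[w]C_g$. By induction,
\[[w]=Z^-Xw+Z^+Xw^{-1}.\]
For each relation $\sum\alpha_ww$, impose $\sum\alpha_w[w]=0$. Multiplying by $XZ^-$ gives $Z^+\sum\alpha_ww=0$, and conjugating by $X$ gives the relation itself.

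These derivations have length $\poly(s)$, so (1) holds after we multiply $\cl P$ by $\poly(s)$. For (2), let the two pairs be Pauli matrices on two qubits and define the other variables by the formulas above.
\end{proof}

Let $\cl G$ be a game in which the two players have the same questions $v$ and answers $a$. We let $\Gamma(\cl G)$ have generators $Y_{v,a}$ and relations
\begin{equation}\label{gamerel}
Y_{v,a}^2=1,\qquad \prod_aY_{v,a}=-1,\qquad (1-Y_{v,a})(1-Y_{v',a'})=0 .
\end{equation}
The last is imposed when $v=v'$ and $a\ne a'$, and when $(v,v')$ has positive probability and $(a,a')$ loses. These say that the $Y_{v,a}^-$ are measurements whose losing products vanish. So $\cl A(\Gamma(\cl G))$ is the algebra of the game, as in \cite{OP}.

\begin{lemma}\label{extract}
Suppose that $\cl G$ has at most $T$ answers, that the $Y_{v,a}$ are words of length at most $T$ in some generators, and that we have a $\delta$-model of \eqref{gamerel}. Then $\cl G$ is won with probability at least $1-\poly(T)\delta$, using $\psi$ and POVMs in the C$^*$-algebras generated by the $A_g$ and by the $B_g$.
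\end{lemma}
\begin{proof}
Put $P_{v,a}=(1-Y_{v,a})/2$. Then $P_{v,a}^*P_{v,a}\approx P_{v,a}$. Expanding the product one factor at a time gives $\prod_aY_{v,a}\approx1-2\sum_aP_{v,a}$. Thus $N_v:=\sum_aP_{v,a}^*P_{v,a}\approx1$.

Let $K_v=\max(N_v,1)^{-1/2}$, so that $K_v\approx 1$, and let $M_{v,a}=K_vP_{v,a}^*P_{v,a}K_v$. Then $\sum_aM_{v,a}\le1$, and $M_{v,a}\approx P_{v,a}$ by Lemma~\ref{move}. Adding the deficit $1-\sum_aM_{v,a}\approx0$ to one outcome gives a POVM. Define Bob's POVMs in the same way from the $P^B_{v,a}$. The probability of the answers $a,a'$ to $v,v'$ is within $\poly(T)\delta$ of $\ex{P_{v,a}P_{v',a'}}$, and this is at most $\delta$ for a losing pair.
\end{proof}

\begin{lemma}\label{round}
In a $\delta$-model, let $U_1,U_2,\dots$ be words of length $\poly(j)$. Suppose that $U_j^2\approx1$ and $U_iU_j\approx U_jU_i$ for $i<j$, with errors $\poly(j)\delta$. After giving each player ancillas, there are commuting symmetries $\bar a_j$ on Alice's side and commuting symmetries $\bar b_j$ on Bob's side with $\bar a_j\approx U_j\approx\bar b_j$, again with errors $\poly(j)\delta$.
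\end{lemma}
\begin{proof}
Give Alice a sequence of qubits in the state $e_0$, with Pauli matrices $X_j,Z_j$. Define unitaries
\[V_j=\tfrac12(1+U_j)+\tfrac12(1-U_j)X_j,\qquad V_{\le j}=V_j\cdots V_1,\]
and put $\bar a_j=V_{\le j}^*Z_jV_{\le j}$. These commute, since $Z_j$ commutes with $V_l$ for $l>j$.

Let $V_i^B$ be defined like $V_i$, using $U_i^B$ and the same qubit. Then $V_{\le i}\approx V_1^B\cdots V_i^B$, and the right side commutes with the $A_g$ and with the later qubits. Since $\|(Z_j-U_j)V_j\psi\|\le\|(1-U_j^2)\psi\|$, it follows that $Z_jV_{\le j}\approx U_jV_{\le j}$. It also follows that $(U_jV_i-V_iU_j)V_{\le i-1}\approx0$ for $i\le j$, and so $U_jV_{\le j}\approx V_{\le j}U_j$. Hence $\bar a_j\approx U_j$. Apply the same argument to the $U_j^B$, with new qubits, to get $\bar b_j$.
\end{proof}

\section{C$^*$-algebras and Programs}

We first need to store infinitely many operators in finitely many. Part (2) below adapts the wreath product trick of \cite{NN}.

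\begin{lemma}\label{store}
\begin{enumerate}
\item For any signs $\epsilon_0,\epsilon_1,\dots$, there are a unitary $S$ and symmetries $\xi,\zeta$ in a $q$-algebra with $(S^j\xi S^{-j}\zeta)^2=\epsilon_j$ for all $j\ge0$.
\item There are words $Y_{k,n,i}$, $0\le i<n$, in a fixed finite set of generators, computable in time $\poly(k,n)$, with the following property. Suppose that for each $k$ we are given symmetries $y_{k,i}$, $0\le i<n_k$, in a $t$-algebra $N_k$. Then the generators can be represented in a $t$-algebra containing every $N_k$ so that $Y_{k,n_k,i}=y_{k,i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take $n$ qubits. Let $S$ be the cyclic shift, let $\xi=X_0$, and let $\zeta$ be the product of the $Z_j$ with $\epsilon_j=-1$. This works for $j<n$, and we pass to an ultraproduct.

For (2), fix $k$, write $n=n_k$, and work in $N_k\otimes M_n\otimes M_2$ with positions indexed by $\bb Z_n$. Let $f$ be $\mathrm{diag}(y_{k,i},1)$ at position $i$. Let $g$ be the flip in $M_2$ at position $0$ and the identity elsewhere. Write the shift of positions as $u=u_1u_2$, a product of two symmetries. Then $(u^{-i}fu^ig)^2$ is $y_{k,i}$ at position $0$ and $1$ elsewhere, so
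\[\prod_{j=0}^{n-1}u^j(u^{-i}fu^ig)^2u^{-j}=y_{k,i}.\]
This word has even length in $f,g,u_1,u_2$. We may therefore tensor all four with $Z$ and assume that they have trace $0$.

Now take the tensor product over $k$. Let $h$ be one of the four letters and $h_k$ its value in the $k$-th factor. The $h_k$ are independent symmetries of trace $0$, so the minimal projections generated by finitely many of them have equal traces. Hence some unitary permutes any finite initial segment of them cyclically. In an ultrapower we get a unitary $S_h$ with $h_k=S_h^kh_0S_h^{-k}$ for all $k$. The four $h_0$ and the four $S_h$ are the required generators.
\end{proof}

\begin{defn}
Let $\cl C$ be a finite set of generators, called {\bf constants}. A {\bf program} is a deterministic Turing machine that starts on a blank tape, runs forever, and has two extra registers holding words $w,w'$ in $\cl C$, initially empty. In one step it may also do one of the following:
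\begin{enumerate}
\item empty a register, or append a constant to it;
\item {\bf assert} $w=1$, or $w=-1$, or $(1-w)(1-w')=0$;
\item {\bf read} $w$, receiving an answer $\pm1$ on which its next state may depend.
\end{enumerate}
The answers determine a {\bf run}. Symmetries representing $\cl C$ {\bf support} a run if every assertion is true and every word that is read equals its answer.
\end{defn}

\begin{thm}\label{higman}
For every program there is a presentation $\Gamma$, whose generators include $\cl C$, with the following properties.
\begin{enumerate}
\item If symmetries in a $t$-algebra $M$ support a run, then they extend to a representation of $\Gamma$ in $M\otimes M_1$, for some $q$-algebra $M_1$.
\item Take a $\delta$-model of a presentation containing $\Gamma$, a run, and a contraction $\Pi$ of length $T$. Suppose that $\|(w-\epsilon)\Pi\psi\|\le\gamma$ whenever $w$ is read with answer $\epsilon$ in the first $T$ steps. Then every assertion $\varphi=0$ made in these steps satisfies
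\[\|\varphi\Pi\psi\|\le\poly(T)(\delta+\gamma),\]
where the polynomial depends only on the program.
\end{enumerate}
\end{thm}
\begin{proof}
We first remove the tape. A Turing machine is simulated, with polynomial overhead, by a finite automaton with a first-in first-out queue of signs that is never read when empty. Add constants $S',\xi',\zeta'$ and two registers $R_{\rm in},R_{\rm out}$, both starting at $\xi'$. To enqueue $\epsilon$, assert $(R_{\rm in}\zeta')^2=\epsilon$ and conjugate $R_{\rm in}$ by $S'$. To dequeue, read $(R_{\rm out}\zeta')^2$ and conjugate $R_{\rm out}$ by $S'$.

We also insert idle steps called {\bf tosses}. Let the machine count its steps, and suppose that simulating $T$ steps takes $O(T^d)$ steps of the automaton. Make $d+1$ tosses whenever the count reaches a power of $2$. Let $c(\tau)$ be the number of tosses before step $\tau$ of the automaton. Then $2^{c(\tau)}\le\poly(\tau)$, and there is an integer $n$ with $\sum_\tau2^{-c(\tau)}\le n$ in every run.

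We now have finitely many states $q$, with an initial state $q_0$ that we may assume never recurs. In state $q$, a register $R$ is replaced by a word $U_{q,R}$ in $R$ and the constants, in which $R$ occurs at most once. A state may assert $\varphi_q=0$ or read a word $D_q$, where $\varphi_q$ and $D_q$ are expressions in the registers and constants. Let $w_{R,\tau}$ be the word in the constants held by $R$ at time $\tau$.

The generators of $\Gamma$ are the constants, a unitary for each register, projections $e_q$, unitaries $W,v_1,\dots,v_n$, and symmetries $X,Z$. Put $W_q=WZ^+$ if $q$ is a toss, and $W_q=W$ otherwise. The relations are as follows.
\begin{itemize}
\item The constants commute with $W$, $X$, $Z$, the $v_i$ and the $e_q$. The registers commute with $X$, $Z$ and the $e_q$. The symmetries $X,Z$ anticommute, and they commute with the $e_q$.
\item $\sum_iv_ie_{q_0}v_i^*=1$ and $Re_{q_0}=w_{R,0}e_{q_0}$.
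\item $RW_qe_q=W_qU_{q,R}e_q$.
\item $(1-e_{q'})W_qe_q=0$ if $q$ does not read and has successor $q'$.
\item $(1-e_{q'})W(1+\epsilon D_q)e_q=0$ if $q$ reads and has successor $q'$ on answer $\epsilon$.
\item $\varphi_qe_q=0$ if $q$ asserts.
\end{itemize}

To prove (1), let $M_1=M_2\otimes\cl R\otimes M'$. Here $\cl R$ is the hyperfinite II$_1$ factor, and $M'$ stores the enqueued signs as in Lemma~\ref{store}(1). Let $X,Z\in M_2$ be Pauli matrices. Choose orthogonal projections $f_\tau\in\cl R$ of trace $2^{-c(\tau)}/n$. Let $e_q$ be the sum of the $f_\tau$ over the times at which the state is $q$, and put
\[R=\sum_\tau f_\tau w_{R,\tau}+\Big(1-\sum_\tau f_\tau\Big).\]
Comparing traces gives the $v_i\in\cl R$. It also gives a unitary $W\in M_2\otimes\cl R$ that carries $f_\tau$ onto $f_{\tau+1}$, or $Z^+f_\tau$ onto $f_{\tau+1}$ when step $\tau$ is a toss. The relations hold on each $f_\tau$.

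To prove (2), let $q_\tau$ be the states along the run. Define contractions of length $O(\tau+1)$ by
\[P_0=e_{q_0}v_i^*,\qquad P_{\tau+1}=e_{q_{\tau+1}}W_{q_\tau}X^{b}P_\tau .\]
Here $i$ is arbitrary, $b\in\{0,1\}$ is arbitrary at a toss, and $b=0$ at other steps. The estimates below hold for all of these choices.

For a constant $g$ we have $gP_\tau\approx P_\tau g$. By induction, $RP_\tau\approx P_\tau w_{R,\tau}$. Since $R$ occurs at most once in $U_{q,R}$, each step only adds $\poly(\tau)\delta$ to the error. Consequently, if $\varphi=0$ is asserted at time $\tau'$, with $\varphi$ written in the constants, then $P_{\tau'}\varphi\approx0$. Multiplying on the left gives
\begin{equation}\label{asserted}
P_\tau\varphi\approx0\qquad\text{for all }\tau\ge\tau'.
\end{equation}
These estimates do not depend on the answers being correct, because the state projections were built into $P_\tau$.

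From now on we allow errors $\poly(T)(\delta+\gamma)$. Suppose that $w$ is read with answer $\epsilon$ at time $\tau$. Then
\[D_{q_\tau}P_\tau\Pi\approx P_\tau w\Pi\approx\epsilon P_\tau\Pi .\]
The second step is the hypothesis when the program is reading, and it is \eqref{asserted} when the queue is being read. So at every step the successor relations give
\[P_{\tau+1}\Pi\approx W_{q_\tau}X^bP_\tau\Pi.\]

Let $\varphi=0$ be asserted at time $\tau'$, and let $N_\tau$ be the maximum of $\|\varphi P_\tau\Pi\psi\|$ over the choices. By \eqref{asserted}, $N_{\tau'}\le\poly(T)\delta$. Now $\varphi$ commutes with $W$ and $X$ up to our errors, and $1\approx Z^++XZ^+X$. Hence, up to an additive error, $N_\tau\le2N_{\tau+1}$ at a toss and $N_\tau\le N_{\tau+1}$ at other steps. Since $2^{c(\tau')}\le\poly(T)$, we get $N_0\le\poly(T)(\delta+\gamma)$. Finally, $\sum_iv_ie_{q_0}v_i^*\approx1$ gives $\|\varphi\Pi\psi\|\le nN_0+\poly(T)\delta$.
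\end{proof}

\section{A Family of Jacobi Matrices}

Let $\lambda<1$ and $\eta>0$ be rationals. Put $E_0=\lambda+\lambda^{-1}$, and define $\lambda_\pm\in(0,1)$ and $\rho_\pm$ by
\[\lambda_\pm+\lambda_\pm^{-1}=E_0\mp\eta,\qquad \rho_\pm=\lambda_\pm^2 .\]
Notice that $\lambda_\pm\to\lambda$ as $\eta\to0$. Taking $\lambda$ close to $1$ and then $\eta$ small, we arrange that
\begin{equation}\label{small}
\rho_-\ge\tfrac23,\qquad \rho_+^2<\rho_-,\qquad \lambda_-^{-1}-\lambda_-+\eta\sum_{j\ge0}(j+1)^2\rho_+^j\le\varepsilon_0 .
\end{equation}
Here $\varepsilon_0$ is an absolute constant that will be chosen in the proof of Lemma~\ref{hop}.

For $x=(x_0,x_1,\dots)\in\{0,1\}^{\bb N}$, write $\theta x=(x_1,x_2,\dots)$. Let $E\in[E_0,E_0+\eta]$. The maps $r\mapsto1/(E-\eta x_0-r)$ preserve $[\lambda_-,\lambda_+]$ and have derivative at most $\rho_+$ there. So there is a unique function $r_E$ with values in this interval such that
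\begin{equation}\label{riccati}
r_E(x)^{-1}+r_E(\theta x)+\eta x_0=E .
\end{equation}
It is continuous, increasing in $x$, and strictly decreasing in $E$. Changing $x_j$ changes each of $r_E(x)$ and $r_E(x)^{-1}$ by at most $\eta\rho_+^j$.

Since $r_{E_0}(0^\infty)=\lambda=r_{E_0+\eta}(1^\infty)$, there is a unique $E(x)$ with $r_{E(x)}(x)=\lambda$. Let $\phi=\phi(x)$ be the positive unit vector in $\ell^2(\bb N)$ with $\phi_n/\phi_{n-1}=r_{E(x)}(\theta^nx)$. By \eqref{riccati}, it is an eigenvector with eigenvalue $E(x)$ of the Jacobi matrix whose quadratic form is
\[J_x(\phi)=2\sum_n\phi_n\phi_{n+1}+\lambda^{-1}\phi_0^2+\eta\sum_nx_n\phi_n^2 .\]
As $\phi$ is positive, $E(x)$ is the maximum of $J_x$ on the unit sphere.

For a finite word $\sigma$, put $\lo(\sigma)=E(\sigma0^\infty)$ and $\hi(\sigma)=E(\sigma1^\infty)$. Let $c_*=\eta(1-\rho_+)$.

\begin{lemma}\label{lengths}
If $\sigma$ has length $k$, then $\hi(\sigma)-\lo(\sigma)\le\eta\rho_+^k$. Moreover, both $\lo(\sigma1)-\lo(\sigma)$ and $\hi(\sigma0)-\lo(\sigma1)$ are at least $c_*\rho_-^k$.
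\end{lemma}
\begin{proof}
Evaluating $J_{x'}$ at $\phi(x)$ gives $E(x')-E(x)\ge\eta\sum_n(x'_n-x_n)\phi_n(x)^2$. Since $\phi_{n+1}^2/\phi_n^2\in[\rho_-,\rho_+]$, we have
\[\sum_{n\ge k}\phi_n^2\le\rho_+^k,\qquad \phi_k^2\ge(1-\rho_+)\rho_-^k,\qquad \sum_{n>k}\phi_n^2\ge2\phi_k^2 .\]
Apply the inequality with $(x,x')$ equal to $(\sigma1^\infty,\sigma0^\infty)$, to $(\sigma0^\infty,\sigma10^\infty)$, and to $(\sigma10^\infty,\sigma01^\infty)$.
\end{proof}

Fix a large constant $C_0$, depending only on $\lambda$ and $\eta$.

\begin{defn}
A prefix-closed set $\cl L$ of binary words is {\bf admissible for $E$} if:
\begin{enumerate}
\item some $x$ with $E(x)=E$ has all of its prefixes in $\cl L$;
\item $\lo(\sigma)\le E$ for all $\sigma\in\cl L$;
\item at most $C_0(\rho_+/\rho_-)^k$ words $\sigma\in\cl L$ of length $k$ have $\hi(\sigma)>E$.
\end{enumerate}
\end{defn}

\begin{prop}\label{tree}
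For each $E\in(E_0,E_0+\eta)$ there is a set $\cl L_E$ admissible for $E$. A fixed algorithm enumerates $\cl L_E$ from any enumeration of the rationals below $E$.
\end{prop}
\begin{proof}
Let $I(\sigma)=[\lo(\sigma),\hi(\sigma)]$. Let $\cl D_0$ consist of the interval $[E_0,E_0+\eta]$. For $k\ge1$, let $\cl D_k$ be its dyadic subdivision into closed intervals of length in $(\frac12c_*\rho_-^{k-1},c_*\rho_-^{k-1}]$.

We assign to each $J\in\cl D_k$ a word $\sigma(J)$ of length $k$ with $J\subseteq I(\sigma(J))$. Suppose that $J\in\cl D_{k+1}$ and that its parent has the word $\sigma$. The intervals $I(\sigma0)$ and $I(\sigma1)$ cover $I(\sigma)$, and by Lemma~\ref{lengths} they overlap in length at least $|J|$. So one of them contains $J$. We take $\sigma0$ if possible and $\sigma1$ otherwise. The endpoints are computable algebraic numbers, so this assignment is computable.

Let $\cl L_E$ be the set of words $\sigma(J)$ for which the left endpoint of $J$ is below $E$. Then (2) is clear. For (1), follow the intervals $J$ with $\min J<E\le\max J$. For (3), if $\hi(\sigma(J))>E$, then $J$ lies within $\eta\rho_+^k$ of $E$, and there are $O((\rho_+/\rho_-)^k)$ such intervals.
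\end{proof}

\section{The Chain Game}

A function of $n$ is {\bf quasi-polynomial} if it is at most $2^{\poly(\log n)}$. The {\bf table} of a game lists its question probabilities and its winning answers. This section is devoted to the following result.

\begin{thm}\label{chain}
Suppose that an algorithm computes, from binary words $\nu$ and $\sigma$, the table of a game $\cl G_{\nu,\sigma}$ in quasi-polynomial time. Then there is a function $L(m)=2^{o(m)}$ with the following property. Let $\nu$ have length $m$, and let $\cl L$ be admissible for $E$. Assume that:
\begin{enumerate}
\item $\Gamma(\cl G_{\nu,\sigma})$ has a $t$-representation for every nonempty $\sigma\in\cl L$;
\item $\omega_t(\cl G_{\nu,\sigma})\le\frac12$ whenever $\sigma\notin\cl L$ and all proper prefixes of $\sigma$ are in $\cl L$.
\end{enumerate}
Then some Bell functional of weight at most $L(m)$ has $t$-value $E$.
\end{thm}

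We begin with the presentation. Its constants are symmetries $\hat p,z_0,z_1$, two triples $S,\xi,\zeta$ and $S'',\xi'',\zeta''$, and the generators of Lemma~\ref{store}(2). Put
\[p=\hat p^{\,+},\qquad c_j=(S^j\xi S^{-j}\zeta)^2,\]
and define $c_j''$ likewise from the second triple. We think of $c_j$ as $(-1)^{x_j}$. We use two programs, neither of which depends on $\nu$.

The first program asserts, for $j=0,1,\dots$, that $c_j^2=1$ and that $c_j$ commutes with every constant.

The second program reads a self-delimiting code of $\nu$ from $c_0'',c_1'',\dots$ and then reads $\hat p$. If the answer is $-1$, it idles. Otherwise, for $k=1,2,\dots$, it reads $c_{k-1}$ and so learns $\sigma=x_0\cdots x_{k-1}$. It then computes $\cl G_{\nu,\sigma}$ and asserts \eqref{gamerel} for the words $Y_{k,n,i}$, where $n$ is the number of question-answer pairs. Stage $k$ ends within a time that is quasi-polynomial in $m+k$.

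Let $\Gamma$ consist of the two presentations given by Theorem~\ref{higman}, sharing only the constants above, together with new generators $c,\xi^{(0)},\xi^{(1)},X,Z,\tilde z_0,\tilde z_1$ and these relations:
\begin{itemize}
\item the first $O(m)$ words $c_j''$ equal the signs that encode $\nu$;
\item $\hat p,z_0,z_1,X,Z$ commute with all of the constants above, and $XZ=-ZX$;
\item $c=c_0$ and $\tilde z_i=z_iZ$;
\item $(1-p)(z_0+z_1)=0$ and $p(1-z_1)=0$;
\item $\xi^{(i)}=\pi_iS\xi S^{-1}+(1-\pi_i)\xi$, where $\pi_1=z_1^+$ and $\pi_0=z_0^+(1-p)$.
\end{itemize}
The size of $\Gamma$ is $\poly(m)$. Let $\cl P$ be its functional from Proposition~\ref{penalty}.

Next we add questions for moving along the chain. For $i=0,1$, let $\cl F_i$ consist of the six factors of $S$, the generators $\zeta,\xi^{(i)},X,Z$, and also $\hat p$ when $i=0$. For each $g\in\cl F_i\cup\{\tilde z_i\}$, Alice gets a question answered by two signs, which gives commuting symmetries $\alpha_{i,g}$ and $A'_{i,g}$. Bob gets two-answer questions with symmetries $b_i$ and $b_i'$. The {\bf tests of type $i$} are the pairs
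\[(\alpha_{i,g},b_i)\ \text{ for } g\in\cl F_i,\qquad(\alpha_{i,X}A'_{i,X},\,b_i'),\qquad(\alpha_{i,\tilde z_i},\,b_i').\]
There are at most $13$ of them. The last two are borrowed from the magic square \cite{Me}, and they force an anticommutation. Let $\cl H_i$ be the average of $\ex{\alpha b}$ over the tests $(\alpha,b)$ of type $i$. Put
\[\cl H=\cl H_0+\cl H_1+(\lambda^{-1}-1)\ex{p}+\eta\ex{c^-},\qquad
\cl Q=\cl P+\sum_{i,g}\|(A'_{i,g}-B_g)\psi\|^2 .\]
Our functional will be $\cl H-K\cl Q$ for a large integer $K$.

\begin{lemma}\label{honest}
For every $K$, the $t$-value of $\cl H-K\cl Q$ is at least $E$.
\end{lemma}
\begin{proof}
Choose $x$ with $E(x)=E$ and with all prefixes in $\cl L$. By Lemma~\ref{store}, we can store $x$ in a triple $S,\xi_*,\zeta$ and store $\nu$ in the second triple. We can also store representations of the games $\cl G_{\nu,\sigma}$ for all nonempty prefixes $\sigma$ of $x$. Add a qubit for $X,Z$.

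Consider the path with vertex set $\bb Z$. Give the vertices $d$ and $-1-d$ the depth $d\ge0$. Color the edges alternately $0$ and $1$, with the central edge $\{-1,0\}$ colored $0$. Let $u_i$ be the permutation matrix that exchanges the ends of every edge of color $i$.

At a vertex of depth $d$, set $\xi=S^d\xi_*S^{-d}$, and set $p=1$ if $d=0$ and $p=0$ otherwise. Set $z_i=1$ at the shallower end of each edge of color $i$ and $z_i=-1$ at the deeper end. On the central edge, give $z_0$ opposite signs at the two ends. Define $c,\xi^{(i)},\tilde z_i$ by their relations.

At each vertex the constants support a run of each program. So Theorem~\ref{higman} and Proposition~\ref{penalty} provide all the measurements for $\cl P$ there. Taking a tensor product, we may place these in a single $t$-algebra $M$, in such a way that $S,\zeta,X,Z$ do not depend on the vertex. Regard them as diagonal elements of $\cl N=B(\ell^2(\bb Z))\bar\otimes M$.

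The operator $\xi^{(i)}$ takes the same value at both ends of an edge of color $i$. So $u_i$ commutes with $\cl F_i$ and anticommutes with $z_i$, and hence $u_iX$ commutes with $\tilde z_i$. Put $A'_{i,g}=g$ and
\[\alpha_{i,g}=b_i=u_i\quad(g\in\cl F_i),\qquad \alpha_{i,\tilde z_i}=b_i'=u_iX .\]
Let Alice and Bob act on the left and right of $L^2(\cl N)$. Let $\psi$ be the diagonal matrix with entry $\phi_d(x)/\sqrt2$ at depth $d$. Then $\cl Q$ is an average of its values at the vertices, so $\cl Q=0$. Also $\cl H=J_x(\phi(x))=E$, where the central edge contributes $\phi_0^2$.

This proves the lemma for $t=qc$. For $t=q$, cut the path to a long finite interval, renormalize $\psi$, and take $\alpha_{i,g},b_i,b_i'$ to be $1$ at a vertex that has lost its partner. The value tends to $E$ as the interval grows. The measurements now lie in a matrix algebra over $M$. Since $M$ is embeddable, they can be lifted from an ultraproduct of matrix algebras, and this gives finite dimensional strategies whose values approximate that of the truncated strategy.
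\end{proof}

For the upper bound, fix a $t$-strategy and put $\delta=\sqrt{\cl Q}$. The strategy is a $\delta$-model of $\Gamma$. Applying Theorem~\ref{higman}(2) to the first program, with $\Pi=1$, gives
\begin{equation}\label{central}
c_j^2\approx1,\qquad c_jg\approx gc_j\quad\text{for every constant } g,
\end{equation}
with errors $\poly(j)\delta$.

So Lemma~\ref{round} applies to $\hat p,z_0,z_1,c_0,c_1,\dots$. It gives each player commuting symmetries whose joint spectrum consists of configurations $(p,z_0,z_1,x)$, where $p\in\{0,1\}$, $z_i=\pm1$ and $x\in\{0,1\}^{\bb N}$. For a function $f$ of the configuration, let $f(\bar a)$ and $f(\bar b)$ denote the corresponding operators. Let $\mu$ be the distribution of Bob's configuration in the state $\psi$.

\begin{lemma}\label{illegal}
Let $\sigma$ have length $k\geq 1$ and suppose that $\omega_t(\cl G_{\nu,\sigma})\le\frac12$. Then
\[\mu(p=1\text{ and }x\text{ begins with }\sigma)\le\kappa(m+k)\,\delta^2,\]
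where $\kappa$ is a fixed quasi-polynomial function.
\end{lemma}
\begin{proof}
Let $\Pi=p\prod_{j<k}\frac12(1+(-1)^{\sigma_j}c_j)$. Consider the run of the second program that reads $\nu$, then $1$, then $\sigma$, up to the end of stage $k$. Let $T$ be a quasi-polynomial bound for its length and for the length of $\Pi$.

By \eqref{central} and the relations of $\Gamma$, Theorem~\ref{higman}(2) applies with $\gamma=\poly(T)\delta$. Also, $\Pi$ commutes with the constants up to $\poly(T)\delta$. So if $\Pi\psi\ne0$, its normalization is the state of a $\delta'$-model of \eqref{gamerel}, where $\delta'=\poly(T)\delta/\|\Pi\psi\|$. Lemma~\ref{extract} then gives a $t$-strategy for $\cl G_{\nu,\sigma}$, and hence $\|\Pi\psi\|\le\poly(T)\delta$. Replacing the factors of $\Pi$ one at a time by Bob's commuting projections gives the result.
\end{proof}

Write $r=r_E$. For a configuration, let $x^{(i)}=\theta x$ if $\pi_i=1$ and let $x^{(i)}=x$ otherwise. Define
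\[F_1=r(x^{(1)})^{z_1},\qquad F_0=r(x^{(0)})^{z_0(1-p)} .\]
We call $z_i$, the signs $(-1)^{x^{(i)}_j}$ for $j\ge0$, and also $\hat p$ when $i=0$, the {\bf coordinates of type $i$}. Then $F_i$ is a function of these coordinates, it takes values in $[\frac12,2]$, and changing the sign of the coordinate $z_i$ inverts it.

\begin{lemma}\label{hop}
We have $\cl H_0+\cl H_1\le\int(F_0+F_1)\,d\mu+O(\delta^2)$, where the implied constant depends neither on $\nu$ nor on the strategy.
\end{lemma}
\begin{proof}
Let $(\alpha,b)$ be a test of type $i$ and put $\Lambda=F_i(\bar b)$. Expanding a square gives
\begin{equation}\label{square}
2\ex{\alpha b}=\ex{\Lambda}+\ex{b\Lambda^{-1}b}-s^2,\qquad s:=\|\Lambda^{1/2}\psi-\Lambda^{-1/2}\alpha b\psi\| .
\end{equation}
Let $\Delta^2$ be the sum of $s^2$ over all tests of both types.

In this proof we use a finer notion of error. When discussing the coordinate $(-1)^{x_j^{(i)}}$, we write $\simeq$ for an error of at most $C(j+1)\Delta+\poly(j)\delta$, and for the other coordinates we take $j=0$. The constant $C$ is absolute. In particular, it does not depend on $\lambda$, $\eta$ or the programs.

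Since $\|\Lambda\psi-\alpha b\psi\|\le2s$, we have
\begin{equation}\label{partner}
\alpha\simeq b\Lambda,\qquad b\simeq\alpha\Lambda .
\end{equation}
The operator $b\Lambda$ is on Bob's side and has norm at most $2$. So for any $P$ on Alice's side,
\[\|P\alpha\psi\|\le2\|P\psi\|+2s\|P\|.\]
Thus we may multiply on the right by a bounded number of the $\alpha$'s.

Put $u=\alpha_{i,X}$. By \eqref{partner}, $\alpha_{i,g}\simeq u$ for every $g\in\cl F_i$. Since $\alpha_{i,g}$ commutes with $A'_{i,g}$ and $A'_{i,g}\simeq B_g\simeq g$, it follows that $ug\simeq gu$. In the same way, the last two tests give $\alpha_{i,\tilde z_i}\simeq uA'_{i,X}\simeq uX$ and $uX\tilde z_i\simeq\tilde z_iuX$. As $u$ commutes with $Z$, the latter reads $uz_iXZ\simeq-z_iuXZ$. Hence $uz_i\simeq-z_iu$.

Each coordinate $h$ of type $i$ is represented by a word $y$, namely $z_i$, $\hat p$ or $(S^j\xi^{(i)}S^{-j}\zeta)^2$. The relation defining $\xi^{(i)}$ shows that the last word is $\pi_ic_{j+1}+(1-\pi_i)c_j$, up to $\poly(j)\delta$. So in all cases
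\[h(\bar a)\approx y\approx h(\bar b),\]
with errors $\poly(j)\delta$. Put $\epsilon_h=-1$ for $h=z_i$ and $\epsilon_h=1$ otherwise. When $h\ne z_i$, the word $y$ has $O(j+1)$ letters, all in $\cl F_i$. Commuting $u$ past the letters one at a time, we get $uyu\simeq\epsilon_hy$ for every $h$. Every $\alpha$ of type $i$ satisfies $\alpha\simeq u$ or $\alpha\simeq uX$, and $X$ commutes with $y$ up to $\poly(j)\delta$. So $\alpha y\alpha\simeq\epsilon_hy$ as well.

Now $\Lambda$ commutes with $h(\bar b)$, so \eqref{partner} gives
\[b\,h(\bar b)\,b\simeq\alpha\, b\Lambda\, h(\bar b)\simeq\alpha y\,b\Lambda\simeq\alpha y\alpha\simeq\epsilon_hh(\bar a).\]
The symmetries $b\,h(\bar b)\,b$ and $h(\bar a)$, for all $h$, commute with one another and so have a joint distribution. Two commuting symmetries $P,P'$ disagree with probability $\frac14\|(P-P')\psi\|^2$. Therefore $b\,h(\bar b)\,b\ne\epsilon_hh(\bar a)$ with probability at most $C^2(j+1)^2\Delta^2+\poly(j)\delta^2$. Likewise $h(\bar a)\ne h(\bar b)$ with probability at most $\poly(j)\delta^2$.

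The operator $b\Lambda^{-1}b$ is $F_i$ evaluated at the family $\epsilon_h\,b\,h(\bar b)\,b$. Changing $z_i$ or $\hat p$ changes $F_i$ by at most $\lambda_-^{-1}-\lambda_-$, and changing $x_j^{(i)}$ changes it by at most $\eta\rho_+^j$. Summing over the coordinates and using \eqref{small}, we obtain
\[|\ex{b\Lambda^{-1}b}-\ex{\Lambda}|\le2C^2\varepsilon_0\Delta^2+O(\delta^2).\]
Substitute this into \eqref{square} and average over the tests. The result is
\[\cl H_0+\cl H_1\le\int(F_0+F_1)\,d\mu-\frac{\Delta^2}{26}+2C^2\varepsilon_0\Delta^2+O(\delta^2).\]
We choose $\varepsilon_0=1/(52C^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chain}]
Alice's symmetries $\hat p$ and $c$ commute with the corresponding $\bar b_j$ and disagree with them with probability $O(\delta^2)$. So Lemma~\ref{hop} gives
\[\cl H\le\int\big(F_0+F_1+(\lambda^{-1}-1)p+\eta x_0\big)\,d\mu+O(\delta^2).\]
Off a set of measure $O(\delta^2)$, the configuration satisfies $(1-p)(z_0+z_1)=0$ and $p(1-z_1)=0$. For such a configuration, $F_0+F_1$ equals $r(\theta x)+r(x)^{-1}$ if $p=0$, and it equals $r(\theta x)+1$ if $p=1$. By \eqref{riccati},
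\[\cl H\le E+\int p\,G(x)\,d\mu+O(\delta^2),\qquad G(x):=\lambda^{-1}-r(x)^{-1}.\]

Notice that $G(x)\le0$ if and only if $E(x)\le E$. If all prefixes of $x$ are in $\cl L$, then $G(x)\le0$ by admissibility and continuity. Otherwise, let $\sigma$ be the longest prefix of $x$ in $\cl L$, and let $k$ be its length. If $\hi(\sigma)\le E$, then again $G(x)\le0$. In the remaining case $G(\sigma0^\infty)\le0$, and so $G(x)=O(\rho_+^k)$.

There are at most $C_0(\rho_+/\rho_-)^k$ words $\sigma$ of length $k$ in this last case, and Lemma~\ref{illegal} applies to each of their one-letter extensions outside $\cl L$. Hence
\[\int p\,G\,d\mu\le O(\delta^2)\sum_{k\ge0}(\rho_+^2/\rho_-)^k\,\kappa(m+k+1).\]
Since $\rho_+^2<\rho_-$, the series converges and its sum is $2^{o(m)}$. So there is an integer $K=2^{o(m)}$ such that $\cl H-K\cl Q\le E$ for every $t$-strategy. By Lemma~\ref{honest}, the $t$-value is exactly $E$. The weight is at most $K\poly(m)$.
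\end{proof}

\section{The Values of Games}

\begin{thm}\label{main}
A real number is the quantum value of a nonlocal game if and only if it lies in $[0,1]$ and is left-computable.
\end{thm}
\begin{proof}
We have already noted that the conditions are necessary. The values $0$ and $1$ are trivial, so let $\beta\in(0,1)$ be left-computable.

For each large $N$, choose a dyadic rational $r_0$ with $O(N)$ binary digits such that
\[E:=2^N(\beta-r_0)\in(E_0,E_0+\eta).\]
Let $\nu$ encode $N$ and $r_0$, so that its length is $m=O(N)$. From $\nu$ one can enumerate the rationals below $E$. By Proposition~\ref{tree}, there is a Turing machine that halts if and only if $\sigma\in\cl L_E$, and whose description is computed from $(\nu,\sigma)$ in polynomial time.

Let $\cl G_{\nu,\sigma}$ be the game that Theorem~\ref{NZ} assigns to this machine. Its table is computed in quasi-polynomial time, by an algorithm that does not depend on $N$. Theorem~\ref{chain}, with $t=q$, now gives a Bell functional with $q$-value $E$ and weight $L=2^{o(N)}$. For large $N$ we have $2^{-N}L\le\min(r_0,1-r_0)$. So Lemma~\ref{togame} gives a game of value $r_0+2^{-N}E=\beta$.
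\end{proof}

\begin{cor}
There are games with quantum value $1/\pi$ and with quantum value equal to Chaitin's halting probability $\Omega$. For the latter game, no computable function of $n$ bounds the dimension needed to come within $1/n$ of the value.
\end{cor}
\begin{proof}
Both numbers are left-computable. The best winning probability in a given dimension is computable, so such a bound would make $\Omega$ computable.
\end{proof}

\begin{thm}\label{commuting}
There is a nonlocal game whose commuting operator value is not computable.
\end{thm}
\begin{proof}
Let $x_k=1$ if $k=2^n$ and the $n$-th Turing machine does not halt, and let $x_k=0$ otherwise. Let $\cl L$ be the set of words that lie below $x$ coordinatewise. It has at most $2k+1$ words of length $k$, so it is admissible for $E=E(x)$.

Take $\nu$ to be empty. If $\sigma$ ends in $0$, let $\cl G_{\nu,\sigma}$ be a game that is always won. If $\sigma$ ends in a $1$ at position $2^n$, let it be the game of Theorem~\ref{Lin} for the $n$-th machine. Otherwise let it be a game that is always lost. Theorem~\ref{chain} and Lemma~\ref{togame} give a game whose commuting operator value is a nonconstant rational affine function of $E$.

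Let $k=2^n$ and let $\sigma=x_0\cdots x_{k-1}$. By Lemma~\ref{lengths}, $E\ge\lo(\sigma)+c_*\rho_-^k$ if $x_k=1$, while $E\le\lo(\sigma)+\eta\rho_+^{2k}$ if $x_k=0$. Since $\rho_+^2<\rho_-$, these cases are separated for large $n$. If $E$ were computable, we could therefore compute $x$ recursively and decide the halting problem.
\end{proof}

\begin{remark}
For the game in Theorem~\ref{commuting}, the hierarchy of \cite{NPA} converges with no computable rate.
\end{remark}

\begin{remark}
We do not know whether every $\beta\in[0,1]$ with $1-\beta$ left-computable is a commuting operator value. Our proof needs games whose tables are of subexponential size, and Theorem~\ref{Lin} does not provide these.
\end{remark}

\section*{Appendix: Background Material}

A {\bf nonlocal game} consists of finite sets of questions for Alice and Bob, a finite set of answers for each question, a rational probability distribution on pairs of questions, and a set of winning answer pairs for each pair of questions.

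A {\bf $qc$-strategy} consists of a unit vector in a Hilbert space and a projection valued measure for each question, such that Alice's projections commute with Bob's. It is a {\bf $q$-strategy} if the space is a tensor product of two finite dimensional spaces, with one player acting on each factor. The value $\omega_t$ is the supremum of the winning probability over $t$-strategies. Allowing POVMs does not change either value \cite{Fr}.

We use the following facts about operator algebras.
\begin{itemize}
\item A tracial von Neumann algebra is {\bf Connes embeddable} if each of its separable subalgebras has a trace-preserving embedding into an ultraproduct of matrix algebras. This property holds for $\cl R$ and is preserved by tensor products and ultraproducts.
\item Every unitary in a II$_1$ factor is a product of six symmetries \cite{BNS}.
\item A perfect synchronous strategy for $\cl G$ gives a trace on $\cl A(\Gamma(\cl G))$, and a finite dimensional one gives a finite dimensional representation (\cite{PSSTW}, \cite{OP}). It therefore gives a $qc$-representation or a $q$-representation of $\Gamma(\cl G)$, respectively.
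\end{itemize}

The next theorem is the refinement of \cite{JNVWY} proved in \cite{NZ}; see also \cite{MS}.

\begin{thm}\label{NZ}
To each Turing machine with a description of length $n$ one can assign a synchronous game, with uniformly distributed questions of constant length and answers of length $\poly(\log n)$. Its winning condition is decided in time $\poly(n)$, uniformly in the machine. If the machine halts, the game has a perfect finite dimensional synchronous strategy. If not, its quantum value is at most $\frac12$.
\end{thm}

The following result of \cite{Lin} is used only for Theorem~\ref{commuting}.

\begin{thm}\label{Lin}
To each Turing machine one can assign a synchronous game whose questions are sampled, and whose winning condition is decided, in polynomial time, uniformly in the machine. If the machine does not halt, the game has a perfect synchronous commuting operator strategy. If it halts, the commuting operator value is at most $\frac12$.
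\end{thm}

\end{document}
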